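\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\s}{\mathbf s}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\tX}{\widetilde X}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{MainTheorem}{Theorem}
\newtheorem{MainCorollary}[MainTheorem]{Corollary}
\numberwithin{equation}{section}

\title{Cyclic Higgs bundles with a long string and Anosov representations}
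\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An $n$-cyclic Higgs bundle is a cycle of $n$ holomorphic bundles joined by the components of the Higgs field. A \emph{string} is a run of consecutive line bundles joined by isomorphisms. We show that, on a closed Riemann surface, every stable $n$-cyclic Higgs bundle with a string of length greater than $n/2$ has projective Anosov holonomy. The rest of the cycle is arbitrary, and the bound is sharp. At length $n/2$ the holonomy is still a quasi-isometric embedding, and it is projective Anosov outside one explicit family. This proves a conjecture of Li and Zhang. It also applies to variations of Hodge structure of arbitrarily large weight and to alternating holomorphic curves in the $6$-pseudosphere. The main tool is a notion of positivity for flat sections which satisfies a Hurwitz theorem.
\end{abstract}
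\maketitle

\section{Introduction}

Let $X$ be a closed Riemann surface of genus $g\geq2$, with canonical bundle $K$ and fundamental group $\Gamma$. A Higgs bundle $(E,\Phi)$ on $X$ is \emph{$n$-cyclic} if
\[E=\bigoplus_{j\in\Z_n}E_j,\qquad \Phi=\sum_j\Phi_j,\qquad \Phi_j:E_j\to E_{j+1}\otimes K.\]
We call the $\Phi_j$ \emph{arrows}. We allow zero summands, and we assume $n\geq3$ and $\deg E=0$. If $(E,\Phi)$ is polystable of rank $N$, solving the Hitchin equations produces a holonomy representation $\rho:\Gamma\to\mathsf{GL}(N,\C)$ \cite{Hi87,Si}. This paper gives a condition on the arrows which forces $\rho$ to be discrete, faithful and Anosov.

Anosov representations were introduced by Labourie \cite{La}; see also \cite{GW}. By \cite{KLP,BPS}, $\rho$ is \emph{projective Anosov} exactly when the two largest singular values satisfy
\[\frac{\sigma_2}{\sigma_1}(\rho(\gamma))\leq Ce^{-c|\gamma|}\]
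for some $c,C>0$, where $|\gamma|$ is the word length. This is hard to read from a Higgs bundle, because the harmonic metric is not explicit. The question arises in the work of Collier and Toulisse \cite{CT}. They describe equivariant alternating holomorphic curves in $\mathbf H^{4,2}$ by $6$-cyclic $\mathsf G_2'$-Higgs bundles containing the chain $K\to\cO\to K^{-1}$, and they ask whether the holonomies are Anosov. We show that the answer depends on the fact that this chain fills half of the cycle, and that the same principle holds for every $n$.

\subsection{Strings}
A \emph{string of length $m\leq n$} is a run of $m$ consecutive summands which are line bundles, such that the $m-1$ arrows between them are isomorphisms. The cycle then reads
\[L\xrightarrow{\,1\,}LK^{-1}\xrightarrow{\,1\,}\cdots\xrightarrow{\,1\,}LK^{1-m}\longrightarrow E_{m+1}\longrightarrow\cdots\longrightarrow E_n\longrightarrow L.\]
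Nothing is assumed about the ranks of $E_{m+1},\dots,E_n$ or about the unlabelled arrows. We call $(E,\Phi)$ \emph{exceptional} if $n$ is even, all $E_j$ are line bundles, and the arrows which are not isomorphisms are exactly two opposite ones, $\Phi_j$ and $\Phi_{j+n/2}$.

\begin{MainTheorem}\label{thm:anosov}
Let $(E,\Phi)$ be a stable $n$-cyclic Higgs bundle on $X$ with a string of length $m$. Suppose that $2m>n$, or that $2m=n$ and $(E,\Phi)$ is not exceptional. Then its holonomy is projective Anosov.
\end{MainTheorem}

Discreteness needs neither stability nor the exclusion of the exceptional family.

\begin{MainTheorem}\label{thm:qi}
The holonomy of a polystable $n$-cyclic Higgs bundle on $X$ with a string of length at least $n/2$ is a quasi-isometric embedding. In particular, it is discrete and faithful.
\end{MainTheorem}

The threshold in Theorem \ref{thm:anosov} cannot be improved.

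\begin{MainTheorem}\label{thm:sharp}
Let $g\geq3$, $m\geq2$ and $n\geq2m$. There is a stable $n$-cyclic Higgs bundle on $X$ with a string of length $m$ whose holonomy is not projective Anosov.
\end{MainTheorem}

Here are three applications. The first is part (2) of the conjecture of Li and Zhang in \cite[\S1.4]{LZ}.

\begin{MainCorollary}\label{cor:applications}
\
\begin{enumerate}
\item Consider a polystable $4$-cyclic Higgs bundle $L\xrightarrow{1}LK^{-1}\to E_3\to E_4\to L$ of any degree, where $E_3$ or $E_4$ is a line bundle. If its holonomy in $\mathsf{PU}(2,N-2)$ is not maximal, it is projective Anosov.
\item Consider an irreducible polarized complex variation of Hodge structure on $X$. Suppose that $m\geq2$ consecutive Hodge bundles form a string, with at most $m-1$ further Hodge degrees on each side. Then the monodromy is projective Anosov.
\item The holonomy of every equivariant alternating holomorphic curve in $\mathbf H^{4,2}$ over a closed surface is a quasi-isometric embedding. It is projective Anosov on the spaces $\mathcal H_d$ of \cite{CT} for all $0<d\leq6g-6$.
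\end{enumerate}
\end{MainCorollary}

The proof compares the string with its mirror image in the cycle. This gives quadratic forms on $E$, and we call a flat section \emph{positive} where they are all positive. Their logarithms are then almost superharmonic, and it follows that nonzero limits of positive sections are positive. We can therefore transport positivity from a Fuchsian model by a continuity method on annuli. The conclusion is that positivity propagates from the axis of a biproximal element to a whole half-plane, and this yields the singular value gap.

\subsection{Related results}
When $m=n$, the holonomy is a Hitchin representation up to a unitary character, and Theorem \ref{thm:anosov} is due to Labourie \cite{La}. Outside higher Teichm\"uller spaces, the earlier results known to us concern strings of length two or three.

Filip \cite{Fi} treated a class of variations of Hodge structure of weight three, and Zhang \cite{Zh} extended this to cyclic $\mathsf{SO}_0(2,3)$-Higgs bundles; see also \cite{YZ}. Bronstein and Davalo \cite{BD} treated a family in $\mathsf{SL}(3,\R)$. The closest work is that of Bronstein, Davalo and Li \cite{BDL}. They settle the case $(m,n)=(2,3)$, apply it to minimal Slodowy slices, and recover the real case of $(3,4)$. They also treat noncompact surfaces and a $5$-cyclic family which is not covered here. For $(m,n)=(2,4)$, Li and Zhang \cite{LZ} proved quasi-isometric embeddedness in the setting of Corollary \ref{cor:applications}(1). Anosov properties of the $\mathsf G_2'$ family have been obtained by Davalo and Evans, as announced in \cite{DE} and reported in \cite{BDL}, so we claim no priority for Corollary \ref{cor:applications}(3).

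These proofs follow either the geodesics of one conformal metric or the gradient lines of one function. A string of length $m$ defines $m-1$ metrics, in general with different geodesics, and this is why we need another method. We do borrow several ideas. Gradient estimates for components of flat sections come from \cite{Fi,Zh,LZ}. Lemma \ref{lem:mirror} uses a maximum principle of the type introduced by Dai and Li \cite{DL}, and a version for $n=4$ is in \cite{LZ}. Our construction of harmonic metrics by exhaustion follows Li and Mochizuki \cite{LM}.

\subsection{Organization of the paper}
In \S\ref{sec:strings} we compare the arrows of a string with their mirror images. Positive sections and their limits are studied in \S\ref{sec:positive}. The continuity method is carried out in \S\ref{sec:strips}, and the results above are deduced in \S\ref{sec:anosov}.

\section{Cyclic harmonic bundles and strings}\label{sec:strings}

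This section fixes notation and proves the pointwise estimate on the Higgs field used throughout. After shortening the string and relabelling, we assume from now on that
\[m\geq2,\qquad n\in\{2m-1,2m\},\qquad E_1,\dots,E_m\ \text{is a string}.\]

\subsection{Definitions}
The grading automorphism of a polystable cyclic Higgs bundle permutes its harmonic metrics. It has finite order, so it fixes one. A \emph{harmonic bundle} will always mean a cyclic Higgs bundle as above, on some Riemann surface, with a harmonic metric $h$ for which the $E_j$ are orthogonal. Such metrics are real analytic.

Let $\nabla$ be the Chern connection and $D=\nabla+\Phi+\Phi^*$ the flat connection. In a coordinate $z$ write $\Phi_j=\phi_j\,dz$, $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$. Let $a_j$ be the operator norm of $\phi_j$. The components of a flat section $s$ satisfy
\begin{equation}\label{eq:flat}
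\nabla_zs_{j+1}=-\phi_js_j,\qquad \nabla_{\bar z}s_j=-\phi_j^*s_{j+1}.
\end{equation}
Setting $c_j=-\langle\phi_js_j,s_{j+1}\rangle$, we obtain
\begin{equation}\label{eq:currents}
\partial|s_j|^2=c_{j-1}+c_j,\qquad \bar\partial c_j=|\phi_js_j|^2+|\phi_j^*s_{j+1}|^2.
\end{equation}
For a nonvanishing holomorphic section $u$ of $E_j$, the Hitchin equations give
\begin{equation}\label{eq:curv}
|u|^2\,\ddb\log|u|^2=|(\nabla_zu)^\perp|^2+|\phi_{j-1}^*u|^2-|\phi_ju|^2,
\end{equation}
where $\perp$ denotes the component orthogonal to $u$.

On $X$, let $V$ be the space of flat sections over the universal cover $\tX$, with the action $\rho$ of $\Gamma$. Note that $|\det\rho|=1$. Over $\tX$, let $F$ be the smallest graded subbundle which contains $E_1$ and is preserved by $\nabla$, $\Phi$ and $\Phi^*$. It contains the string and descends to $X$, and $E=F\oplus F^\perp$ as harmonic bundles. We say that $E$ is \emph{generated} if $F=E$. Stable bundles are generated, and so is $F$.

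\begin{definition}
A \emph{mirror pair} is a pair $(j,k)$ with $1\leq j\leq m-1$ and $k=-j$ or $k=2m-j$ in $\Z_n$. A harmonic bundle is \emph{strict} if $a_k<a_j$ everywhere, for every mirror pair.
\end{definition}

The arrow $\Phi_k$ is never one of the $m-1$ arrows of the string. The two kinds of mirror pair agree when $n$ is even. They are exchanged by passing to the dual bundle, graded by $(E^*)_j=E_{m+1-j}^*$.

\subsection{The mirror inequality}

\begin{lemma}\label{lem:mirror}
Consider a harmonic bundle on a connected surface which is strict outside a compact set, possibly the whole surface. Either it is strict, or $a_k\equiv a_j$ for all mirror pairs of one kind.
\end{lemma}

\begin{proof}
At a point where $a_k>0$, choose unit vectors $u,v$ with $\phi_ku=a_kv$. Extend $u$ holomorphically with $\nabla u=0$ at that point. Then $\log(|\phi_ku|^2/|u|^2)$ touches $\log a_k^2$ from below. By \eqref{eq:curv}, its $\ddb$ at that point is
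\begin{equation}\label{eq:test}
2a_k^2-|\phi_{k-1}^*u|^2-|\phi_{k+1}v|^2+a_k^{-2}|((\nabla_z\phi_k)u)^\perp|^2.
\end{equation}
Hence, in the barrier sense,
\begin{equation}\label{eq:toda}
\ddb\log a_k^2\geq2a_k^2-a_{k-1}^2-a_{k+1}^2,
\end{equation}
and equality holds for the arrows of the string.

By duality it suffices to treat $k=-j$. Put $w_j=\log(a_{-j}^2/a_j^2)$ and $\delta_j=a_{-j}^2-a_j^2$. Then
\begin{equation}\label{eq:w}
\ddb w_j\geq2\delta_j-\delta_{j-1}-\delta_{j+1}\qquad(1\leq j\leq m-1).
\end{equation}
Here $\delta_0=0$, while $\delta_m=0$ for $n$ even and $\delta_m=-\delta_{m-1}$ for $n$ odd.

Suppose $\sum_j\max(w_j,0)$ has a positive maximum at $x$, and let $J=\{j:w_j(x)>0\}$. Then $\sum_{j\in J}w_j$ has a maximum at $x$. When \eqref{eq:w} is summed over $J$, each maximal interval $[i,i']\subset J$ contributes $\delta_i-\delta_{i-1}+\delta_{i'}-\delta_{i'+1}>0$. This is a contradiction.

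Thus all $w_j\leq0$, and $\ddb w_j\geq3\delta_j\geq3a_j^2w_j$. By the strong maximum principle \cite{Ca}, each $w_j$ is negative or identically zero. In the second case \eqref{eq:w} forces its neighbours to vanish too.
\end{proof}

\begin{lemma}\label{lem:equality}
Let $E$ be a generated harmonic bundle on $X$ which is not strict. Then $E$ is exceptional or has a string of length $n$.
\end{lemma}

\begin{proof}
We may assume $a_{-j}\equiv a_j$. For $k=-1,\dots,1-m$, the function $\log a_k^2$ is then smooth and satisfies \eqref{eq:toda} with equality. Comparing with \eqref{eq:test}, for $E$ and for its dual, shows that every choice of $u,v$ satisfies
\[|\phi_{k-1}^*u|=a_{k-1},\qquad|\phi_{k+1}v|=a_{k+1},\qquad(\nabla_z\phi_k)u\in\C v,\qquad(\nabla_z\phi_k)^*v\in\C u.\]
Since $E_0\neq0$ and $E$ is generated, one of $\phi_0,\phi_m$ is nonzero on some disc, and it has rank one there. On this disc, the first two identities show inductively that the directions of $u$ and $v$ are unique for each $k$. Together with the string, they form lines $L_i\subset E_i$ whose sum is preserved by $\Phi$ and $\Phi^*$.

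By the last two identities, $\nabla(\phi_k^*\phi_k)$ preserves the simple eigenline $L_k$, and $\nabla(\phi_k\phi_k^*)$ preserves $L_{k+1}$. So the lines are parallel. Their sum extends to a flat subbundle on $\tX$, which stays graded and invariant by analyticity. It therefore equals $E$. All arrows are now isomorphisms of line bundles, except possibly $\Phi_0$ and, for $n$ even, $\Phi_m$.
\end{proof}

\begin{lemma}\label{lem:irreducible}
Let $E$ be a generated harmonic bundle on $X$. Let $\mathcal A$ be the algebra of $\nabla$-parallel endomorphisms on $\tX$ commuting with $\Phi$ and $\Phi^*$. Its elements of degree zero are scalars. If $E$ is also strict, every finite index subgroup of $\Gamma$ acts irreducibly on $V$.
\end{lemma}

\begin{proof}
An element of degree zero acts on $E_1$ by a constant, and the corresponding eigenbundle contains $F=E$.

If a finite index subgroup is reducible, the harmonic bundle splits on a finite cover \cite{Co}, and $\mathcal A\neq\C$. The algebra $\mathcal A$ is $\Z_n$-graded and closed under adjoints. So it contains a unitary element of degree $d\neq0$. Taking a power, we may assume that $d$ is a proper divisor of $n$, so $d\leq n/2$. If $d<m$, all arrows are isomorphisms of line bundles, which is impossible since $\deg K\neq0$. If $d=m$, then $a_{m-j}=a_{-j}<a_j$ for $1\leq j\leq m-1$. Replacing $j$ by $m-j$ gives a contradiction.
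\end{proof}

\section{Positive flat sections}\label{sec:positive}

In this section we define positivity, prove that it passes to limits, and describe it in a Fuchsian model.

\subsection{Positive pairs}
A \emph{pair} $\s=(s,\kappa)$ consists of a nonzero flat section and a number $\kappa\geq0$. Pairs are rescaled by $(s,\kappa)\mapsto(\zeta s,|\zeta|^2\kappa)$ for $\zeta\in\C^*$. We identify $s$ with $(s,0)$. Define functions $B_j,B_j'$ by $B_0=\kappa$, $B_m'=0$ and
\begin{equation}\label{eq:B}
B_j+B_{j-1}=|s_j|^2-|s_{1-j}|^2,\qquad B_j'+B_{j+1}'=|s_{j+1}|^2-|s_{2m-j}|^2
\end{equation}
for $1\leq j\leq m-1$. By \eqref{eq:currents},
\begin{equation}\label{eq:dB}
\partial B_j=c_j-c_{-j},\qquad\partial B_j'=c_j-c_{2m-j}.
\end{equation}
Thus each of these functions belongs to a mirror pair $(j,k)$.

\begin{definition}
A pair is \emph{positive} at $x$ if $B_j(x)>0$ and $B_j'(x)>0$ for $1\leq j\leq m-1$.
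\end{definition}

Suppose these functions are nonnegative at $x$. Then \eqref{eq:B} gives $\kappa\leq|s_1|^2$ and, for every mirror pair,
\begin{equation}\label{eq:dominate}
|s_{k+1}|\leq|s_j|,\qquad|s_k|\leq|s_{j+1}|.
\end{equation}
So every component of $s$ is bounded by a component in the string. Moreover, the function $B$ belonging to $(j,k)$ satisfies
\begin{equation}\label{eq:gradient}
|\partial B|\geq(a_j-a_k)|s_j||s_{j+1}|.
\end{equation}
Where $\s$ is positive, $s_1,\dots,s_m$ are nonzero. If the bundle is strict, the functions $B_j,B_j'$ have no critical point there.

For a point $y$, let $s^y$ be a flat section whose value at $y$ is a unit vector of $E_1$. Put $\s^y=(s^y,1)$.

\begin{lemma}\label{lem:local}
In a strict harmonic bundle, $\s^y$ is positive on a punctured neighbourhood of $y$. This neighbourhood can be chosen locally uniformly in the harmonic bundle, for the smooth topology.
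\end{lemma}

\begin{proof}
The functions $B_j,B_j'$ with $1\leq j\leq m-1$ vanish at $y$. Take $z(y)=0$ and integrate \eqref{eq:flat} radially. For $0\leq i\leq m-1$ we have $i<n/2$, so
\[s_{1+i}=\frac{(-z)^i}{i!}\phi^is(y)+O(|z|^{i+1}),\qquad s_{1-i}=\frac{(-\bar z)^i}{i!}(\phi^*)^is(y)+O(|z|^{i+1}).\]
Also $s_{-j}=O(|z|^j)$ for $j\leq m-1$. Up to errors $O(|z|^{2j+1})$, we get
\[zc_j=\frac{(a_1\cdots a_j)^2}{(j-1)!\,j!}|z|^{2j},\qquad zc_{-j}=0,\qquad|zc_{1-j}|\leq\frac{(a_0\cdots a_{1-j})^2}{(j-1)!\,j!}|z|^{2j}.\]
The index $2m-j$ equals $-j$ for $n$ even. For $n$ odd it equals $1-j$, and then $a_{1-i}<a_i$ by strictness. By \eqref{eq:dB}, all the radial derivatives are positive near $y$.
\end{proof}

\subsection{Limits of positive pairs}
The following inequality is the key computation. When the terms indexed by the mirror arrow vanish, it is a form of the bilinear equation for Toda tau functions.

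\begin{lemma}\label{lem:super}
Let $s$ be flat and $(j,k)$ a mirror pair. Suppose $\partial\beta=c_j-c_k$ and
\[0<\beta\leq\min\big(|s_j|^2-|s_{k+1}|^2,\ |s_{j+1}|^2-|s_k|^2\big).\]
Then $\ddb\log\beta\leq a_j^2+a_k^2$.
\end{lemma}

\begin{proof}
Put $a=a_j$ and $(p,q,p',q')=(|s_j|,|s_{j+1}|,|s_{k+1}|,|s_k|)$. Write $|c_k|=bp'q'$ with $0\leq b\leq a_k$, taking $b=0$ if $p'q'=0$. By Cauchy--Schwarz, $|\phi_ks_k|\geq bq'$ and $|\phi_k^*s_{k+1}|\geq bp'$. So \eqref{eq:currents} gives
\[\ddb\beta\leq a^2(p^2+q^2)-b^2(p'^2+q'^2),\qquad|\partial\beta|^2\geq(apq-bp'q')^2.\]
It follows that
\[\beta\,\ddb\beta-|\partial\beta|^2-(a^2+b^2)\beta^2\leq2ab\,pqp'q'-a^2(p^2-\beta)(q^2-\beta)-b^2(p'^2+\beta)(q'^2+\beta).\]
Now $(p^2-\beta)(p'^2+\beta)=p^2p'^2+\beta(p^2-p'^2-\beta)\geq p^2p'^2$, and likewise for $q$. The right side is therefore nonpositive, by the inequality of arithmetic and geometric means.
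\end{proof}

\begin{proposition}[Hurwitz property]\label{prop:hurwitz}
Let a sequence of harmonic bundles converge in $C^\infty_{\rm loc}$ on an open set $U$ to a strict one, and let pairs $\s_\nu$ converge to a pair $\s$. Suppose that on each compact subset of $U$, the pair $\s_\nu$ is positive for large $\nu$. Then $\s$ is positive on $U$.
\end{proposition}

\begin{proof}
We may assume that $U$ is a disc. The functions $B_j,B_j'$ of $\s$ are nonnegative, so their zeros are critical points. By \eqref{eq:gradient}, it suffices to show that $s_1,\dots,s_m$ never vanish.

Suppose $n\geq4$. For a positive pair, Lemma \ref{lem:super} applies to $B_1,\dots,B_{m-2},B'_{m-1}$ if $m\geq3$. If $n=4$ it applies to $\min(B_1,B_1')$, since $B_1-B_1'$ is constant. Let $\beta_\nu\to\beta$ be one of these functions, with mirror pair $(j,k)$. It is enough to prove $\beta>0$, because this implies $s_j\neq0$ and $s_{j+1}\neq0$.

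If $\beta\equiv0$, then \eqref{eq:currents} and \eqref{eq:dominate} give
\[0=\ddb\beta\geq(a_j^2-a_k^2)(|s_j|^2+|s_{j+1}|^2).\]
So $s_j\equiv0\equiv s_{j+1}$. All string components then vanish by \eqref{eq:flat}, and $s=0$ by \eqref{eq:dominate}. This is excluded.

Suppose $\beta(x)=0$. As $\beta$ is analytic and not identically zero, some directional derivative of order $d\geq1$ is nonzero at $x$. The same derivative of $\beta_\nu$ is bounded away from zero on a fixed disc about $x$. By van der Corput's sublevel estimate, $\{\beta_\nu<\epsilon\}$ has area at most $C\epsilon^{1/d}$ in this disc. The averages of $\log\beta_\nu$ over the disc are therefore bounded below. Lemma \ref{lem:super} and the mean value inequality now bound $\log\beta_\nu(x)$ below, a contradiction.

Finally let $n=3$, and suppose $s_1(x)=0$. Then $s_3(x)=0$, $\kappa=0$ and $s_2(x)\neq0$. With $z(x)=0$, equation \eqref{eq:flat} gives
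\[B_1=(a_1^2-a_2^2)|s_2(x)|^2|z|^2+O(|z|^3).\]
This is a strict local minimum, so $B_1(\s_\nu)$ has a critical point near $x$ for large $\nu$. That contradicts \eqref{eq:gradient}. A zero of $s_2$ is excluded in the same way, using $B_1'$.
\end{proof}

On $X$, we call a flat section \emph{entire} if it is positive on all of $\tX$.

\begin{corollary}\label{cor:uniform}
For a strict harmonic bundle on $X$, the entire sections form a closed subset of $\PP(V)$. There is $\epsilon>0$ such that, if $s$ is entire and $s'\in V$ satisfies $|s'-s|\leq\epsilon|s|$ everywhere, then $s'$ is entire.
\end{corollary}

\begin{proof}
Closedness is Proposition \ref{prop:hurwitz}. By compactness of this invariant set and of $X$, the ratios $B_j/|s|^2$ and $B_j'/|s|^2$ have a positive lower bound over all entire $s$ and all points.
\end{proof}

We will also use the following observation several times:
\begin{equation}\label{eq:noplane}
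\text{a space of flat sections whose nonzero elements are all positive at $x$ has dimension}\leq1.
\end{equation}
Indeed, $s\mapsto s_1(x)$ is injective on such a space.

\subsection{The model}
Normalize the hyperbolic metric $\lambda|dz|^2$ by $\ddb\log\lambda=2\lambda$. The \emph{model} is the following strict harmonic bundle on the hyperbolic plane. The string is the $(m-1)$-st symmetric power of the uniformizing harmonic bundle of rank two, so $a_j^2=j(m-j)\lambda$. The other summands are trivial flat hermitian bundles, and the other arrows vanish.

Along a unit speed geodesic, in a suitable parallel unitary frame, flat sections solve $\dot s=Ms$. Here $M_{j,j+1}=M_{j+1,j}=\sqrt{j(m-j)}$ for $1\leq j\leq m-1$, and all other entries vanish. The extreme eigenvalues $\pm(m-1)$ of $M$ are simple. We call the corresponding eigenlines \emph{top} and \emph{bottom}. For $\eta$ at infinity, let $e^\eta$ be the $(m-1)$-st power of the rank two flat section decaying towards $\eta$. It spans the bottom line along every geodesic ending at $\eta$, and different points $\eta$ give different lines.

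\begin{lemma}\label{lem:model}
The following hold in the model.
\begin{enumerate}
\item The section $e^\eta$ is positive everywhere.
\item The pair $\s^y$ is positive away from $y$, and $s^y$ has nonzero top component along every geodesic.
\item Let $(s,\kappa)$ be positive everywhere. Along a geodesic ending at $\eta$, either $s$ has nonzero top component or $s\in\C e^\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a geodesic, $\dot B_j=\dot B_j'=2M_{j,j+1}\Re(s_j\bar s_{j+1})$. For an eigenvector $v$ with eigenvalue $\mu$, this gives
\begin{equation}\label{eq:eigen}
\mu B_j'=M_{j,j+1}\Re(v_j\bar v_{j+1}),
\end{equation}
and the same holds for $B_j$ if $\kappa=0$. The top eigenvector has positive string entries. Applying this to the geodesics leaving $\eta$ proves (1).

Along a geodesic leaving $y$, the string entries of $s^y$ are positive at positive times. So $B_j$ and $B_j'$ increase from zero. Moreover $|s^y(x)|$ is comparable to $\exp((m-1)d(x,y))$. This proves (2).

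For (3), let $\mu$ be the largest eigenvalue occurring in $s$, and let $v$ be the corresponding component. Translate along the geodesic and rescale. Since $\kappa\leq|s|^2$, the pairs converge to some $(v,\kappa')$, which is positive by Proposition \ref{prop:hurwitz}. The string part of $v$ is a multiple of a real eigenvector, and its entries are nonzero. By \eqref{eq:eigen}, the products $v_j\bar v_{j+1}$ all have the same sign. The Perron--Frobenius theorem gives $\mu=\pm(m-1)$.
\end{proof}

\section{Harmonic bundles on strips}\label{sec:strips}

Fix a generated harmonic bundle $(E,\Phi,h)$ on $X$ and a nontrivial $\gamma\in\Gamma$. In this section we approximate $h$ by $\gamma$-invariant metrics which can be deformed to the model. We then transport positivity along the deformation.

\subsection{The deformation}
Write $\vartheta=\Im z$, and identify $\tX$ with $\{|\vartheta|<\pi/2\}$ so that $\gamma z=z+\ell$. The axis of $\gamma$ is $\R$. The strip $S_r=\{|\vartheta|<r\pi/2\}$ has hyperbolic density $\lambda_r=(2r\cos(\vartheta/r))^{-2}$, and $\lambda=\lambda_1$. For $t\in[0,1]$, define $\Phi^t$ by multiplying all arrows other than $\Phi_1,\dots,\Phi_{m-1}$ by $t$.

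\begin{proposition}\label{prop:metrics}
For $3/4<r<1$, there are $\gamma$-invariant graded harmonic metrics $h_{r,t}$ for $(E,\Phi^t)$ on $S_r$, continuous in $t$ in $C^\infty_{\rm loc}$, with the following properties.
\begin{enumerate}
\item For $t=0$, the harmonic bundle is isomorphic to the model.
\item Fix $r$. Let $t_\nu\in[0,1]$, and let $x_\nu\in S_r$ have Euclidean distance $\epsilon_\nu\to0$ to the upper or lower boundary. Pull back by $w\mapsto x_\nu\pm\epsilon_\nu w$, respectively. In suitable graded frames, a subsequence converges smoothly to the model on $\{\Im w<1\}$.
\item As $r\to1$, $h_{r,1}$ converges to $h$ in $C^\infty_{\rm loc}$.
\end{enumerate}
All these harmonic bundles are strict.
\end{proposition}

\begin{proof}
For two metrics, put $Q=h_1^{-1}h_2$ and
\[\mathsf d(h_1,h_2)=\log\max(\tr Q,\tr Q^{-1})-\log N\geq0.\]
Let $\tau(h_1)$ be the coefficient of $F_{h_1}+[\Phi,\Phi^{*_{h_1}}]$ in the coordinate $z$. We use three standard facts; see \cite[\S2]{LM}.
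\begin{itemize}
\item On a compact surface with boundary, there is a unique harmonic metric with given boundary values \cite{Do}. By uniqueness, it is graded if they are.
\item If $h_2$ is harmonic, then $\ddb\,\mathsf d(h_1,h_2)\geq-|\tau(h_1)|$ weakly. If both metrics are harmonic, $\tr Q$ is subharmonic, and it is harmonic only if $Q$ is holomorphic and commutes with $\Phi$ \cite[Lemma 3.1]{Si}.
\item For a convergent sequence of Higgs fields, harmonic metrics which are locally uniformly bounded, together with their inverses, subconverge smoothly. Indeed, their curvatures are locally bounded and interior elliptic estimates apply.
\end{itemize}

Choose a graded metric $\hat h$ on $X$ with $\det\hat h=\det h$ and with $a_j^2=j(m-j)\lambda$ on the string. Define $\hat h_r$ on $S_r$ by multiplying $\hat h|_{E_j}$ by $(\lambda_r/\lambda)^{j-(m+1)/2}$ for $1\leq j\leq m$. Then $a_j^2=j(m-j)\lambda_r$. On $E_j$, both $\ddb\log\hat h$ and the contribution of the string arrows to $a_{j-1}^2-a_j^2$ change by $(2j-m-1)(\lambda_r-\lambda)$. These changes cancel in $\tau$. The norms of the other arrows do not increase, since $\lambda_r\geq\lambda$. Hence $|\tau(\hat h_r)|\leq C\lambda$ for $\Phi^t$, with $C$ independent of $r$ and $t$.

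Solve the Dirichlet problem with boundary values $\hat h_r$ on compact annuli exhausting $S_r/\langle\gamma\rangle$. Since $\ddb\log\cos\vartheta=-\lambda$, a subsequence converges to a harmonic metric with
\begin{equation}\label{eq:barrier}
\mathsf d(\hat h_r,h_{r,t})\leq C\log\frac{\cos\vartheta}{\cos(r\pi/2)}.
\end{equation}
By the maximum principle, it is the only $\gamma$-invariant harmonic metric asymptotic to $\hat h_r$ at the boundary, and $\det h_{r,t}=\det h$. Uniqueness and compactness give continuity in $t$.

For $t=0$, the summands outside the string are flat. By uniqueness, the metric on the string is the scalar multiple of $\hat h_r$ with flat determinant and the same asymptotics. This proves (1).

For (2), periodicity lets us assume that $x_\nu$ converges in $\tX$. Near the limit, choose graded holomorphic frames with $\phi_j=1$ on the string. Multiply the frame of $E_j$ by $\epsilon_\nu^{j-(m+1)/2}$ for $1\leq j\leq m$. In the coordinate $w$, the string arrows are still $1$, the other arrows tend to zero, and $\hat h_r$ tends to the model metric. By \eqref{eq:barrier} and compactness, $h_{r,t_\nu}$ has the same limit. Strictness follows from (2) and Lemma \ref{lem:mirror}.

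For (3), consider the lines $|\vartheta|=(2r-1)\pi/2$. There, $\lambda_r/\lambda$ and the right side of \eqref{eq:barrier} are bounded independently of $r$. So $\mathsf d(h,h_{r,1})$ is uniformly bounded on these lines, hence between them. Every sequence $r\to1$ therefore has a subsequence for which $h_{r,1}$ converges to a harmonic metric $h_\infty$ at bounded distance from $h$.

Choose points at which $\tr(h^{-1}h_\infty)$ approaches its supremum, and move them by $\Gamma$ into a compact set. In the limit we get a graded harmonic metric $h'$ such that $\tr(h^{-1}h')$ attains this supremum, and hence is constant. Then $h^{-1}h'$ is self-adjoint, holomorphic and commutes with $\Phi$. It is scalar by Lemma \ref{lem:irreducible}, and it has determinant one. So the supremum is $N$. Since $\det(h^{-1}h_\infty)=1$, we conclude that $h_\infty=h$.
\end{proof}

We identify flat sections for different $(r,t)$ through their values at $z=0$.

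\subsection{Positivity up to the boundary}
Fix $r$. The vertical rays running to $\partial S_r$ are geodesics of $\lambda_r|dz|^2$. Along them, flat sections solve $\nabla_{\tau}s=M(x)s$, where $\tau$ is now arclength and $M(x)$ is hermitian. By Proposition \ref{prop:metrics}(2), $M(x)$ approaches $M$ in suitable graded unitary frames, and $\nabla_\tau M(x)\to0$, uniformly in $t$.

Let $C_x$ be the open cone of vectors making a small fixed angle with the top eigenline of $M(x)$. By the spectral gap and Lemma \ref{lem:model}(1), we can choose this angle, a constant $\epsilon>0$ and a collar of $\partial S_r$ so that, for all $t$ and all $x$ in the collar:
\begin{itemize}
\item a flat section with $s(x)\in C_x$ stays in the cones along the outward vertical ray, with $\frac{d}{d\tau}\log|s|\geq\frac12$;
\item if $s(x)\in C_x$, then $B_j\geq\epsilon|s|^2-\kappa$ and $B_j'\geq\epsilon|s|^2$ at $x$.
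\end{itemize}

\begin{definition}
A pair is \emph{good} at a point of $S_r$ if it is positive there. It is \emph{good} at a point of $\partial S_r$ if $s(x)\in C_x$ for some $x$ in the collar on the vertical ray ending there.
\end{definition}

Here $\partial S_r$ consists of the two horizontal boundary lines, and $\overline S_r$ is the closed strip in $\C$.

\begin{lemma}\label{lem:good}
\
\begin{enumerate}
\item The set of $(t,\s,x)$ such that $\s$ is good at $x\in\overline S_r$ is open. On this set $B_1'$ is continuous, if it is given the value $+\infty$ on $\partial S_r$.
\item Let $U\subset\overline S_r$ be relatively open. If $(t_\nu,\s_\nu)\to(t,\s)$ and all $\s_\nu$ are good on $U$, then $\s$ is good on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the two properties of the cones. In (2), $\s$ is positive on $U\cap S_r$ by Proposition \ref{prop:hurwitz}. Suppose it is not good at $p\in U\cap\partial S_r$.

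Take any sequence $x_\nu\to p$ on the vertical ray, and blow up $\s$ as in Proposition \ref{prop:metrics}(2), normalizing $|s(x_\nu)|=1$. A subsequence converges to an everywhere positive pair of the model. This pair never enters the cones along $\Re w=0$. By Lemma \ref{lem:model}(3), its section lies in $\C e^\eta$, where $\eta$ is the upper endpoint of that line. There are two consequences. First, $\frac d{d\tau}\log|s|\to1-m$, so $B_1'(\s)\to0$ along the ray to $p$. Second, $e^\eta$ enters the cones along $\Re w=\pm1$, so $\s$ is good at boundary points arbitrarily close to $p$ on both sides.

Choose a closed rectangle $R\subset U$, one of whose sides joins two such points around $p$. The pair $\s$ is good on the other three closed sides. By (1), $B_1'(\s_\nu)\geq c>0$ on them for large $\nu$. This function is infinite on the fourth side and has no interior critical point. So it is at least $c$ on $R$. In the limit, this contradicts $B_1'(\s)\to0$.
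\end{proof}

\subsection{The continuity method}
A linear map is \emph{proximal} if it has a simple eigenvalue of larger modulus than all the others. Its \emph{repelling hyperplane} is the sum of the other generalized eigenspaces. An automorphism $A$ is \emph{biproximal} if $A$ and $A^{-1}$ are proximal. A vector is then \emph{transverse} if it lies in neither repelling hyperplane.

Let $A=A_{r,t}$ be the monodromy $(As)(z)=\gamma^{-1}s(z+\ell)$. It satisfies $|\det A|=1$. A pair $(s,\kappa)$ is good at $z+\ell$ if and only if $(As,\kappa)$ is good at $z$.

\begin{proposition}\label{prop:eigen}
For all $t$, the map $A$ is biproximal, and the attracting eigenvectors $s^\pm$ of $A^{\pm1}$ are good on $\overline S_r$.
\end{proposition}

\begin{proof}
For $t=0$, the eigenvectors are the sections $e^\eta$ of the two endpoints of the axis, and Lemma \ref{lem:model} applies. The statement is open in $t$ by Lemma \ref{lem:good}(1), since $\overline S_r/\langle\gamma\rangle$ is compact.

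We prove closedness for $A$; the argument for $A^{-1}$ is the same. At a limit value of $t$, Lemma \ref{lem:good}(2) gives an everywhere good eigenvector $s^+$ whose eigenvalue has maximal modulus. Suppose $A$ is not proximal. Then $s^+$ lies in an invariant plane $P$ on which both eigenvalues have the same modulus.

Let $O\subset\PP(P)$ be the open set of sections which are good on $\overline S_r\cap\{0\leq\Re z\leq\ell\}$. The set $Z=\bigcap_{i\in\Z}A^iO$ of everywhere good sections is closed and contains $[s^+]$. If $A|_P$ is diagonalizable, it acts on $\PP(P)$ by isometries of a round metric. A small metric neighbourhood of $Z$ is then invariant and contained in $O$, so $Z$ is open. Otherwise, $A$ acts by a translation on $\C=\PP(P)\setminus\{[s^+]\}$. As $\C\setminus O$ is compact, $Z\cap\C$ is open and nonempty. In both cases $Z=\PP(P)$, which contradicts \eqref{eq:noplane}.
\end{proof}

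\begin{proposition}\label{prop:strip}
\
\begin{enumerate}
\item For all $t$ and all $y\in S_r$, the section $s^y$ is transverse, and $\s^y$ is good on $\overline S_r\setminus\{y\}$.
\item Fix $t$, and consider a path of transverse pairs which are positive on $\R$. If one of them is good on $\overline S_r\cap\{\vartheta\geq0\}$, then all are. The same holds for $\{\vartheta\leq0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $s$ is transverse, the pairs $(A^{\pm i}s,\kappa)$ converge after rescaling to $(s^\pm,0)$ as $i\to\infty$. The convergence is locally uniform in $(t,\s)$. So $\s$ is good on $\{|\Re z|\geq L\}$, for a locally uniform $L$. Part (2) follows, because goodness on the half-strip is then open and closed along the path by Lemma \ref{lem:good}.

The dual harmonic bundles also satisfy parts (1) and (2) of Proposition \ref{prop:metrics}, so Proposition \ref{prop:eigen} applies to them. The repelling hyperplanes of $A^{\pm1}$ are thus kernels of everywhere positive flat sections of $E^*$. These have nonzero string components, so $s^y$ is transverse.

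The set of $t$ for which $\s^y$ is good away from $y$ contains $0$ by Lemma \ref{lem:model}(2). It is closed by Lemma \ref{lem:good}(2). It is open by Lemma \ref{lem:local} near $y$, by transversality for large $|\Re z|$, and by Lemma \ref{lem:good}(1) on the remaining compact set.
\end{proof}

\subsection{Return to the closed surface}
We now take $t=1$ and let $r\to1$. Let $d_1$ be the distance of the metric $a_1^2|dz|^2$.

\begin{proposition}\label{prop:cosh}
If $E$ is generated and $n$ is even, then $|s_1^y(x)|\geq\cosh d_1(x,y)$ for all $x,y\in\tX$.
\end{proposition}

\begin{proof}
Work first with $h_{r,1}$ and the pair $\s^y$. The functions $B_1$ and $B_1'$ have the same derivative and vanish at $y$. Call this common function $B$. We have $|s_1|^2-|s_0|^2=B+1$ and $|s_2|^2-|s_{-1}|^2\geq B$. Hence
\[|\partial B|\geq a_1\big(|s_1||s_2|-|s_0||s_{-1}|\big)\geq a_1\sqrt{B(B+1)}.\]
So $f=\operatorname{arsinh}\sqrt B$ has gradient of norm at least one away from $y$, for the complete metric $a_1^2|dz|^2$ on $S_r$. The descending gradient line from $x$ has length at most $f(x)$ and must end at $y$. Thus $|s_1(x)|\geq\cosh f(x)\geq\cosh d_1(x,y)$. This passes to the limit $r\to1$, since the metrics converge locally uniformly to a complete one.
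\end{proof}

Assume for the rest of this section that $E$ is also strict. By Proposition \ref{prop:hurwitz}, $\s^y$ is positive on $\tX\setminus\{y\}$. Normalized limits of the eigenvectors $s^\pm$ are entire, so entire sections exist.

Call an open half-plane $H\subset\tX$ \emph{admissible} if it is bounded by the axis of some $\gamma$ with $\rho(\gamma)$ biproximal. Let $\cU_\gamma$ be the set of pairs which are transverse for $\rho(\gamma)$ and positive on its axis.

\begin{proposition}\label{prop:half}
Let $H$ be admissible. The set $\cU_\gamma$ is open and contains $\s^y$ for all $y\notin\overline H$. Let $\cU_H$ be the connected component containing these pairs. Then every pair in $\cU_H$ is positive on $H$.
\end{proposition}

\begin{proof}
The maps $A_{r,1}$ converge to the biproximal map $\rho(\gamma)^{-1}$. So their extreme eigenvectors converge, as do those of the duals, and the limits are entire. As in Proposition \ref{prop:strip}, it follows that $s^y$ is transverse. Hence $\s^y\in\cU_\gamma$.

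Every pair of $\cU_\gamma$ has a neighbourhood whose elements are transverse and positive on the axis, both for $h$ and for all $h_{r,1}$ with $r$ near $1$. For large $|\Re z|$ this follows from uniform attraction to the extreme eigenvectors, and the rest of the axis is compact.

Given $\s\in\cU_H$, join it to some $\s^y$ by a path in $\cU_H$. For $r$ near $1$, extend this path by a short segment to the pair $\s^y$ of $h_{r,1}$. Proposition \ref{prop:strip} shows that $\s$ is positive on $H\cap S_r$ for $h_{r,1}$. Now apply Proposition \ref{prop:hurwitz}.
\end{proof}

\section{The Anosov property}\label{sec:anosov}

In this section we turn Proposition \ref{prop:half} into a gap between singular values. The results of the introduction follow from the next statement.

\begin{theorem}\label{thm:core}
The holonomy of a strict and generated harmonic bundle on $X$ is projective Anosov.
\end{theorem}

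We fix such a bundle until \S\ref{ss:main}. Choose $o\in\tX$ and put $\|s\|=|s(o)|$, so that $\|\rho(\gamma)s\|=|s(\gamma^{-1}o)|$. Since $X$ is compact, $\log|s|$ is Lipschitz, uniformly over nonzero $s\in V$.

\subsection{Biproximal elements}

\begin{lemma}\label{lem:rankone}
The closure of $\C\rho(\Gamma)$ in $\operatorname{End}(V)$ contains an element of rank one.
\end{lemma}

\begin{proof}
Let $T$ be a nonzero element of minimal rank in this semigroup, and let $P$ be its image. Entire sections span $V$ by irreducibility, so $Ts\neq0$ for some entire $s$. The section $Ts$ is entire by Corollary \ref{cor:uniform}.

Any two nonzero sections in $P$ have comparable norms on $\tX$. Otherwise, a limit of maps $\rho(\gamma)T/\|\rho(\gamma)T\|$ would have smaller rank. By Corollary \ref{cor:uniform}, the entire sections are then open and closed in $\PP(P)$. So $\dim P=1$ by \eqref{eq:noplane}.
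\end{proof}

The next argument is a standard one going back to Tits \cite{Ti}.

\begin{lemma}\label{lem:axes}
Let $s\in V$ be nonzero, and let $I_+,I_-$ be disjoint open arcs of $\partial\tX$. There is $\gamma\in\Gamma$, with one fixed point in each arc, such that $\rho(\gamma)$ is biproximal and $s$ is transverse.
\end{lemma}

\begin{proof}
Choose a finite index subgroup $\Gamma_0$ whose image has connected Zariski closure $G\subset\mathsf{GL}(V)$. It acts irreducibly by Lemma \ref{lem:irreducible}. We omit $\rho$, and take limits in $\PP(\operatorname{End}V)$.

By Lemma \ref{lem:rankone}, there are $\gamma_\nu\in\Gamma_0$ with $\gamma_\nu\to T$ of rank one and $\gamma_\nu^{-1}\to T'$. Choose $a\in\Gamma_0$ such that both maps $T_\pm=Ta^{\pm1}T'$ are nonzero. They have rank one, and $\delta_\nu=\gamma_\nu a\gamma_\nu^{-1}$ satisfies $\delta_\nu^{\pm1}\to T_\pm$. We may assume $\delta_\nu^{\pm1}o\to\zeta_\pm\in\partial\tX$.

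Consider the $(b,c)\in G\times G$ for which $bT_+c^{-1}$ and $cT_-b^{-1}$ have nonzero trace and do not kill $s$. They form a nonempty Zariski open set. By minimality of the action on $\partial\tX$, finitely many translates of $\{b\in\Gamma_0:b\zeta_+\in I_+\}$ cover $\Gamma_0$. This set is therefore Zariski dense, and so is $\{c\in\Gamma_0:c\zeta_-\in I_-\}$. Choose $b,c$ satisfying all these conditions. Then $\gamma=b\delta_\nu c^{-1}$ works for large $\nu$.
\end{proof}

\subsection{The singular value gap}
For a half-plane $H$, let $\partial_\infty H$ be its closed arc at infinity. Define $\cG\subset\partial\tX\times\PP(V)$ to be the set of $(\xi,[s])$ such that $s$ is entire and
\[(s,0)\in\overline{\cU_H}\quad\text{for every admissible }H\text{ with }\xi\notin\partial_\infty H.\]
This set is closed and $\Gamma$-invariant. If $\rho(\gamma)$ is biproximal, the pairs $\s^{\gamma^iy}$ converge after rescaling to $(s,0)$, where $s$ is the attracting eigenvector. So $\cG$ contains $(\gamma^+,[s])$, where $\gamma^+$ is the attracting fixed point. By minimality, $\cG$ projects onto $\partial\tX$.

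Write $\sigma_i(x,x')$ for the singular values of $D$-parallel transport from $x$ to $x'$.

\begin{lemma}\label{lem:dominant}
\
\begin{enumerate}
\item Let $(\xi,[s])\in\cG$ and $\eta\in\partial\tX\setminus\{\xi\}$. There are a neighbourhood of $\eta$ and a constant $C$ such that $|s'|\leq C\|s'\|\,|s|$ there, for all $s'\in V$.
\item There is a constant $C_0$ such that $\sigma_1(x,x')\leq C_0|s(x')|/|s(x)|$ whenever $(\xi,[s])\in\cG$ and $x$ lies on the geodesic ray from $x'$ to $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:axes}, there is $\gamma$ whose axis separates $\xi$ from $\eta$, with $\rho(\gamma)$ biproximal and $s$ transverse. Let $H$ be the half-plane on the side of $\eta$. Then $s\in\cU_\gamma\cap\overline{\cU_H}=\cU_H$. By Proposition \ref{prop:half}, there is $\epsilon>0$ such that $s+s'$ is positive on $H$ whenever $\|s'\|\leq\epsilon$.

For such $s'$, the string components of $s+\zeta s'$ do not vanish on $H$ when $|\zeta|\leq1$. Thus $|s_j'|<|s_j|$ for $1\leq j\leq m$. Applying \eqref{eq:dominate} to $s+s'$ gives $|s+s'|\leq2\sqrt n\,|s|$ on $H$. This proves (1).

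Suppose (2) fails along a sequence. Using $\Gamma$, we may assume that $x_\nu$ stays bounded, that $s_\nu\to s$ with $(\xi_\nu,[s_\nu])\to(\xi,[s])\in\cG$, and that $x_\nu'\to\eta\in\partial\tX$. Then $\eta\neq\xi$. By (1), we have $|s_\nu(x_\nu')|\geq|s(x_\nu')|/2$ and $\sigma_1(x_\nu,x_\nu')\leq C|s(x_\nu')|$ for large $\nu$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
If $x'$ lies on the geodesic segment from $x$ to $x''$, Lemma \ref{lem:dominant}(2) gives
\[\sigma_1(x,x'')\geq C_0^{-2}\,\sigma_1(x,x')\,\sigma_1(x',x'').\]
The product $\sigma_1\sigma_2$ is submultiplicative. So $C_0^4\sigma_2/\sigma_1$ is submultiplicative along geodesics. To prove exponential decay, it is therefore enough to show that $(\sigma_2/\sigma_1)(\rho(\gamma))\to0$ as $|\gamma|\to\infty$.

Suppose not. Then there is a sequence with $\rho(\gamma_\nu)/\|\rho(\gamma_\nu)\|\to T$ of rank at least two, $\gamma_\nu o\to\xi$ and $\gamma_\nu^{-1}o\to\eta$. Choose $(\xi_0,[e])\in\cG$ with $\xi_0\neq\eta$, and put $s=Te$. For every $x$ we have $\gamma_\nu^{-1}x\to\eta$. So Lemma \ref{lem:dominant}(1) gives
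\begin{equation}\label{eq:image}
|Te'|\leq C\|e'\|\,|s|\quad\text{on }\tX,\text{ for all }e'\in V.
\end{equation}
In particular $s\neq0$. Since $\gamma_\nu\xi_0\to\xi$, we get $(\xi,[s])\in\cG$. Let $P$ be the image of $T$, and set
\[Z=\{[u]\in\PP(P):(\xi,[u])\in\cG\}.\]
This set is closed and nonempty. We show that it is open.

Let $[u]\in Z$. Apply Lemma \ref{lem:dominant}(2) to both $s$ and $u$. It shows that $|s|/|u|$ changes by a factor at most $C_0$ along any ray to $\xi$. All such rays are asymptotic, so $|s|/|u|$ is bounded on $\tX$. By \eqref{eq:image} and Corollary \ref{cor:uniform}, there is a ball about $u$ in $P$ consisting of entire sections with norms comparable to $|u|$.

Let $H$ be admissible with $\xi\notin\partial_\infty H$, and let $\gamma$ define its boundary. By Lemma \ref{lem:dominant}(1), each section in this ball dominates every flat section near both endpoints of the axis. It is therefore transverse for $\rho(\gamma)$. So the ball lies in $\cU_\gamma$. It is connected and its centre lies in $\overline{\cU_H}$, so it lies in $\cU_H$. The ball does not depend on $H$, and we conclude that $Z$ is open.

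Thus $Z=\PP(P)$, which contradicts \eqref{eq:noplane}.
\end{proof}

\subsection{Proofs of the main results}\label{ss:main}

\begin{proof}[Proof of Theorem \ref{thm:anosov}]
A bundle with a string longer than $n/2$ is not exceptional. Shorten the string to length $\lceil n/2\rceil$. The harmonic bundle is generated, because it is stable. If it is strict, Theorem \ref{thm:core} applies. Otherwise it has a string of length $n$, by Lemma \ref{lem:equality}. It is then a Higgs bundle of the Hitchin section \cite{Hi92}, twisted by a line bundle of degree zero. Its holonomy is projective Anosov by \cite{La}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qi}]
Since $|\det\rho|=1$, it suffices to show that $\sigma_1(\rho(\gamma))$ grows exponentially in $|\gamma|$. We may replace $E$ by its generated summand $F$. For $n$ even, apply Proposition \ref{prop:cosh}. For $n$ odd, there are no exceptional bundles, and the previous proof shows that the holonomy of $F$ is projective Anosov.
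\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:applications}]
(1) Pass to a finite cover on which the rank divides the degree, and twist by a line bundle to reach degree zero. This does not affect the Anosov property. By \cite[Lemma 2.5]{LZ}, non-maximality implies $a_3<a_1$ everywhere. So $a_3\leq\theta a_1$ for some $\theta<1$, and Theorem \ref{thm:core} applies to $F$. The complement $F^\perp$ lies in $E_3\oplus E_4$, so its parallel transport has norm at most $e^{\theta d_1}$. By Proposition \ref{prop:cosh}, that of $F$ has norm at least $\cosh d_1$. Hence $\sigma_2/\sigma_1$ decays exponentially for $F\oplus F^\perp$.

(2) Reduce the Hodge grading modulo $n=2m-1$. No other Hodge bundle is added to a summand of the string, and Theorem \ref{thm:anosov} applies.

(3) By \cite[\S5.2]{CT}, the associated Higgs bundle is polystable and $6$-cyclic, with summands
\[K,\quad\cO,\quad K^{-1},\quad\mathcal B^{-1}K,\quad\mathcal B\oplus\mathcal B^{-1},\quad\mathcal BK^{-1}.\]
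It is stable when $d=\deg\mathcal B>0$. The first three summands form a string. The fifth has rank two, so the bundle is not exceptional. Apply Theorems \ref{thm:anosov} and \ref{thm:qi}.
\end{proof}

\subsection{The case $n\geq2m$}
We end with the examples showing that the threshold is sharp. For $m=2$ they are maximal representations in $\mathsf{Sp}(4,\R)$, and the conclusion also follows from work of Davalo \cite{Da}.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Choose $p\in X$ and put $L=K^{(2m-1)/2}(-p)$. For $1\leq j\leq m$, let $E_j=LK^{1-j}$ and $E_{2m+1-j}=E_j^{-1}$. Let the remaining summands be zero. Make both halves into strings, and join them by the canonical section $\Phi_m$ of $L^{-2}K^{2m-1}=\cO(2p)$. Let all other arrows vanish.

Since $\deg E_j>0$ for $j\leq m$, every proper tail $E_i\oplus\dots\oplus E_{2m}$ has negative degree. So this system of Hodge bundles is stable. Its Higgs field is symmetric for the natural pairing, so $\rho$ is conjugate into $\mathsf{SL}(2m,\R)$.

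Regard the bundle as $2m$-cyclic. Since $\phi_0=0$, equation \eqref{eq:flat} shows that $\langle\,\cdot\,,s_1\rangle$ is a holomorphic section of $L^{-1}$ for every $s\in V$. It vanishes identically only if $s=0$. By the classical Hurwitz theorem, the lines $[s]$ for which $s_1$ has no zero form a closed invariant subset of $\PP(V)$. This subset is nonempty by Proposition \ref{prop:cosh}, so it spans $V$ by irreducibility. It therefore contains the attracting line of every proximal element.

Suppose $\rho$ is projective Anosov. Then this subset contains the limit curve, which consists of real lines. Evaluating $s_1$ identifies the pullback of $L$ to $(\tX\times\partial\tX)/\Gamma=T^1X$ with the complexification of a real line bundle. So the pullback of $L^2$ is trivial. By the Gysin sequence, $2g-2$ divides $2\deg L=(2m-1)(2g-2)-2$. This is impossible for $g\geq3$.
\end{proof}

\end{document}
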